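\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\newcommand{\D}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ph}{\varphi}
\newcommand{\Geo}{\mathsf{Geo}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Hull}{\mathsf{Hull}}

\begin{document}

\title[The word problem in free Burnside groups of even exponent]
{On geodesics and the word problem in free Burnside groups of even exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 2^{48}$ be divisible by $2^9$ or odd. We prove that the word and conjugacy problems for the free Burnside group $B(m,n)$ are solvable in deterministic polynomial time. Moreover, the union of all geodesics between two given vertices of the Cayley graph can be constructed in polynomial time. This answers a question of Grigorchuk and Ivanov, including the case of even exponents, in which the finite subgroups have unbounded order.

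We also prove their conjecture that the Dehn $1$-function of the minimal presentation of $B(m,n)$ is at most $x^{1+\e_n}$ with $\e_n\to0$. One can take $\e_n=3/(\log_2n-20)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F(\A)$ be the free group over an alphabet $\A=\{a_1,\dots,a_m\}$, $m\ge2$, and let $B(m,n)=F(\A)/F(\A)^n$ be the free Burnside group of exponent $n$. Throughout the article we assume that
\begin{equation}\label{n}
n\ge 2^{48},\qquad\text{and $n$ is divisible by $2^9$ or is odd.}
\end{equation}
Order the words over $\A^{\pm1}$ so that shorter words come first. The {\em periods} $A_1,A_2,\dots$ are defined by induction: $A_i$ is the first word of infinite order in the group $B(i-1)=\langle\,\A\,\|\,A_1^n,\dots,A_{i-1}^n\,\rangle$. Ivanov \cite{Iv94} proved that this process never stops, that
\begin{equation}\label{pr}
B(m,n)=\langle\ \A\ \|\ A_1^n,\ A_2^n,\ \dots\ \rangle
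\end{equation}
is a minimal presentation, and that the word and conjugacy problems for $B(m,n)$ are solvable. The theory for large odd $n$ goes back to Novikov and Adian \cite{NA} and to Ol'shanskii \cite{Ol82,Ol89}. Other treatments of even exponents are due to Lysenok \cite{Lys96} and Coulon \cite{Cou}.

Following Grigorchuk and Ivanov \cite{GI}, let $f_j(x)$, $j=0,1,2$, be the least number such that every word of length at most $x$ that is trivial in $B(m,n)$ bounds a van Kampen diagram over \eqref{pr} with at most $f_j(x)$ cells of dimension $j$. It is proved in \cite{GI} that $f_1(x)\le x^{19/12}$, and hence that the word and conjugacy problems for $B(m,n)$ are in {\bf NP}. For odd $n$, there is an earlier cubic bound on $f_2$ due to Storozhev \cite[Section 28.2]{Ol89}. Membership in {\bf NP} is also the upper bound quoted by Ol'shanskii and Shpilrain \cite{OSh}. Part (a) of the following problem is a question of \cite{GI}, and part (b) is a conjecture made there.

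\begin{prob}\label{prob}
$(\mathrm a)$ Is the word problem for $B(m,n)$ in {\bf P}? Is it in {\bf coNP}, or is it {\bf NP}-complete?

$(\mathrm b)$ Is $f_1(x)\le x^{1+\e_n}$, where $\e_n\to0$ as $n\to\infty$?
\end{prob}

We solve both parts for all exponents \eqref{n}. Our main result gives more than a solution of the word problem.

\begin{thm}\label{main}
Let $n$ satisfy \eqref{n}. There is a deterministic algorithm that, given a word $W$, constructs in time polynomial in $|W|$ the union of all geodesics from $1$ to $W$ in the Cayley graph of $B(m,n)$. In particular, the length of $W$ in $B(m,n)$ and its shortlex normal form are computable in polynomial time.
\end{thm}

\begin{cor}\label{conj}
The word and conjugacy problems for $B(m,n)$ are in {\bf P}.
\end{cor}

Thus neither problem is {\bf NP}-complete, unless ${\bf P}={\bf NP}$. The algorithm is uniform in $m$, which gives the following.

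\begin{cor}\label{ident}
Let $n$ satisfy \eqref{n} and be fixed. It can be decided in polynomial time whether a given word, in any number of variables, is a law in all groups of exponent $n$.
\end{cor}

Let us explain the difficulty presented by even exponents. A path in the Cayley graph can be rerouted around a cycle labeled $A_i^n$ that runs alongside it. This is the turn of Novikov and Adian. The cycle need not meet the path, so to detect it one must first understand the Cayley graph at a smaller scale. This suggests a recursion with logarithmically many levels. When $n$ is even, the cycles come in parallel families indexed by finite $2$-groups $\F(A_i)$, whose orders are unbounded. A recursion that examined each member of a family would have unbounded branching and would not give a polynomial bound.

We use one approximate representative for the whole family. It is supplied by any shortest word $Z$ such that a prescribed power of $Z$ can be read alongside the path. The algorithm never determines whether $Z$ is a period, since it only needs the equality $Z^n=1$. The representative locates a geodesic up to a small relative error, and the error is corrected at the next scale. The branching is then bounded, and the members of the family are recovered only at the last level of the recursion.

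\medskip

For part (b) of Problem~\ref{prob}, we prove

\begin{thm}\label{dehn}
Let $n$ satisfy \eqref{n} and $\e_n=3/(\log_2n-20)$. Then
$$
f_1(x)\le x^{1+\e_n},\qquad f_0(x)\le 2x^{1+\e_n},\qquad f_2(x)\le \tfrac2n x^{1+\e_n}.
$$
The same bounds hold for the finite presentations of the groups $B(i)$.
\end{thm}

According to \cite{OS}, an unpublished result of Mikhailov gives a bound of this form for the verbal Dehn function of the Burnside variety of large odd exponent. That result motivated the conjecture in \cite{GI}.

All our proofs rest on Ivanov's lemmas on reduced diagrams \cite{Iv94}, and we list the facts used at the beginning of Section~2. The method of cutting a diagram around a face that is almost entirely contiguous to the boundary comes from \cite[Section 28.2]{Ol89} and \cite[Section 4]{GI}. The degree of the polynomial that we obtain in Theorem~\ref{main} is enormous and depends on $n$. The following questions are not answered here.

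\begin{prob}
Can the degree in Theorem~\ref{main} be made independent of $n$? What is the complexity of the word problem for large even $n$ not divisible by $2^9$?
\end{prob}

\section{Proof of Theorem~\ref{main}}

Put $G=B(m,n)$, and let $X$ be its Cayley graph, with metric $d$ and the left action of $G$. For a path $q$, we write $q_-$, $q_+$ for its endpoints, $\ph(q)$ for its label, and $q(\xi)$ for the point at distance $\xi$ from $q_-$ along $q$. Set
$$
\rho=0.95,\qquad \gamma=2^{-33},\qquad \omega=10^{-8}.
$$
A path in $X$ is a {\em quasigeodesic} if $d(q_-,q_+)\ge\rho|q|$ for each of its subpaths $q$.

Diagrams are disk diagrams over \eqref{pr}, and a face labeled $A_j^{\pm n}$ has {\em rank} $j$. We use the terminology of \cite{Iv94}, as in \cite[Section 4]{GI}. The boundary of a contiguity subdiagram $\Ga$ of a face $\Pi$ to a section $w$ of $\p\D$ consists of two side arcs and two contiguity arcs $\Ga\wedge w$, $\Ga\wedge\p\Pi$. The {\em degree} of $\Ga$ is $|\Ga\wedge\p\Pi|/|\p\Pi|$. A common edge of two sections is a {\em bond} between them. So is the union of a face with two disjoint contiguity subdiagrams of degree at least $0.01$ to these sections. Two disjoint bonds, together with the part of $\D$ between them, form a contiguity subdiagram between the sections.

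We need the following results of \cite{Iv94}, in which $\D$ denotes a reduced diagram. The numerical bounds in (I3) and (I4) are weaker than the original ones.

\begin{itemize}
\item[(I1)] (Lemmas 6.2, 9.8.) A word that is trivial in $G$, or in $B(i)$, bounds a reduced diagram over the corresponding presentation. Subdiagrams of $\D$ are reduced. Every face $\Pi$ of $\D$ satisfies $\rho|\p\Pi|\le|\p\D|$.

\item[(I2)] (Lemmas 3.1, 5.7, 9.8.) Let $\D$ have a face, and let $\p\D$ be divided into at most four sections. Then some face $\Pi$ has pairwise disjoint contiguity subdiagrams to these sections, at most one to each, whose degrees add up to more than $0.99$. For each such subdiagram $\Ga$, the side arcs are shorter than $\gamma|\p\Pi|$, and $\Ga\wedge\p\Pi$ is a smooth section of $\p\Ga$ whose rank is that of $\Pi$.

\item[(I3)] (The definition of smooth sections and Lemmas 6.1, 9.8.) A section with an $A_j^{\pm1}$-periodic label is smooth of rank $j$ if all faces of $\D$ have rank less than $j$. Smoothness passes to subpaths and subdiagrams. If $\p\D=qt$ and $q$ is smooth, then $\rho|q|\le|t|$. If $\Ga$ is a contiguity subdiagram of degree at least $0.01$ of a face to a smooth section $q$ of rank $j$, then $|\Ga\wedge q|<2^{10}|A_j|$.

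\item[(I4)] (Lemmas 18.3, 18.5.) Let $\F(A_j)$ be the maximal finite subgroup of $B(j-1)$ normalized by $A_j$. Suppose that all faces of $\D$ have rank less than $j$, that $\p\D=bpcq^{-1}$, and that $\ph(p)$, $\ph(q)$ are $A_j$-periodic. Suppose also that there is a contiguity subdiagram between $p$ and $q$ with both contiguity arcs longer than $10^{-4}n|A_j|$. Then a phase vertex of $p$ is joined to a phase vertex of $q$ by a path whose label represents an element of $\F(A_j)$. (A phase vertex is one at which a copy of $A_j$ begins or ends.)

\item[(I5)] (Lemmas 6.3, 9.2; cf.\ the proof of \cite[Corollary 1.11]{GI}.) If $U,V$ are nontrivial and conjugate in $G$, then $U'S=SV'$ in $G$ for some cyclic permutations $U',V'$ of $U,V$ and a word $S$ with $|S|\le0.005(|U|+|V|)$.
\end{itemize}

Call a section of $\p\D$ {\em taut} if $|t|\ge\rho|q|$ for each of its subpaths $q$ and each path $t$ in $\D$ with the same endpoints as $q$. Smooth sections are taut by (I3). A section that maps to a quasigeodesic of $X$ is also taut.

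\begin{lem}\label{deg}
Let $\Ga$ be one of the subdiagrams in {\rm(I2)}, of degree $\delta$, between a face of perimeter $P$ and a section $w$. Then $|\Ga\wedge w|\ge(\rho\delta-2\gamma)P$. If $w$ is taut, then $|\Ga\wedge w|<0.527P$ and $\delta<0.526$. If $w$ is smooth of rank $j$ and $\delta\ge0.01$, then $P<1.1\cdot10^5|A_j|$.
\end{lem}

\begin{proof}
The first inequality is (I3) applied to $\Ga$. The ends of $\Ga\wedge w$ are joined by a path of length at most $(\min(\delta,1-\delta)+2\gamma)P$. If $w$ is taut, this bounds $\rho|\Ga\wedge w|$, and both estimates follow. The last claim follows from the first one and (I3).
\end{proof}

The next lemma, which is related to \cite[Lemma 6.5]{Iv94}, finds a bond in a prescribed part of a narrow quadrilateral.

\begin{lem}\label{window}
Let $\D$ be reduced and $\p\D=bucq^{-1}$, where $u,q$ are taut, $L=|q|>0$ and $|b|,|c|\le L/40$. Let $I\subset[0,L]$ be an interval of length $L/5$. Then either $q(I)$ meets a common edge of $q$ and $u$, or there is a face $\Pi$ with disjoint contiguity subdiagrams $\Ga_u,\Ga_q$ to $u,q$, as in {\rm(I2)}, such that
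\begin{itemize}
\item[(a)] both degrees are at least $0.01$, and $\Ga_q\wedge q$ meets $q(I)$;
\item[(b)] $|\p\Pi|<2.27L$, and each of the two arcs of $\p\Pi$ between the contiguity arcs is shorter than $L/20$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\lambda=L/40$ and $I=[s,t]$. Since $|u|\le(L+2\lambda)/\rho$, all faces have perimeter less than $2.27L$ by (I1). Call a subdiagram $E$ {\em admissible} if $\p E=b'u'c'(q')^{-1}$, where $u'$ is a subpath of $u$, $q'=q([s',t'])$, and
$$
|b'|,|c'|\le\lambda,\qquad s'+1.5|b'|\le s+1.5\lambda,\qquad t'-1.5|c'|\ge t-1.5\lambda .
$$
The diagram $\D$ is admissible. Choose an admissible $E$ with the fewest faces. As $t'-s'\ge L/8$, every path from $b'$ to $c'$ has length at least
\begin{equation}\label{far}
\rho L/8-2\lambda>0.06L .
\end{equation}

Suppose that $E$ is a tree. An edge of $q'$ containing the midpoint of $q(I)$ is traversed by $\p E$ a second time. This does not happen on the simple path $q'$. Nor does it happen on $b'$ or $c'$, because the midpoint is at distance at least $\rho L/16>\lambda$ from both ends of $q'$. So the edge lies on $u$.

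Otherwise apply (I2) to $E$. We obtain a face $\Pi$ of perimeter $P$ and subdiagrams $\Ga_b,\Ga_u,\Ga_c,\Ga_q$ of degrees $\delta_b,\delta_u,\delta_c,\delta_q$, where an absent subdiagram has degree $0$. Two consecutive subdiagrams are connected by a {\em bridge}, which consists of a side arc of each and the arc of $\p\Pi$ between them. A bridge is shorter than $0.0101P$. If we skip a subdiagram of degree less than $0.01$, the resulting bridge is shorter than $0.0201P<0.06L$.

Assume that $\min(\delta_u,\delta_q)<0.01$. By \eqref{far}, one of $\Ga_b,\Ga_c$ is absent, say $\Ga_c$. By Lemma~\ref{deg}, $\delta_b>0.99-0.526-0.01=0.454$, and $b'=b_1b_2b_3$ with $b_2=\Ga_b\wedge b'$ and $|b_2|>0.431P$. Take the bridge that faces $c'$. Prefix it by $b_1$ if $\Ga_q$ is absent, and append $b_3$ to it if $\Ga_u$ is absent. The result is a path $b''$ from a vertex $q(s'')$ to $u$ with $|b''|\le|b'|-0.42P$. If $\Ga_q$ is absent, then $s''=s'$. If it is present, then $|b''|\le|b'|-|b_1|-0.42P$ and
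$$
s''-s'\le\rho^{-1}\bigl(|b_1|+(0.0101+0.526)P\bigr)\le1.5(|b_1|+0.42P).
$$
In both cases, cutting along $b''$ gives an admissible subdiagram without $\Pi$, a contradiction. Hence $\delta_u,\delta_q\ge0.01$.

Assume that $\Ga_q\wedge q$ lies in $q([0,s))$. If $\Ga_c$ were present, the end of $\Ga_q\wedge q$ would be joined to $q(t')$ by a path shorter than $0.0101P+\lambda<\rho(t'-s)$, which is impossible. So there is a bridge from $\Ga_q$ to $\Ga_u$ facing $c'$. Its length is less than $0.0101\cdot2.27L<\lambda$, and cutting along it again gives a smaller admissible subdiagram. By symmetry, $\Ga_q\wedge q$ does not lie in $q((t,L])$ either. This proves (a).

Finally, the arc of $\p\Pi$ between $\Ga_q$ and $\Ga_u$ on the side of $b'$ has length at most $(0.01+\delta_b)P\le0.01P+(\lambda+2\gamma P)/\rho<L/20$. The same holds on the side of $c'$.
\end{proof}

\begin{lem}\label{thin}
Let $\D$ be reduced and $\p\D=bpcq^{-1}$, where $p$ is smooth of rank $j$ and $q$ is taut. Put $P=n|A_j|$ and $\tau=4\gamma P$. Call a vertex of $q$ {\em close} if a path in $\D$ of length at most $\tau$ joins it to $p$.
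\begin{itemize}
\item[(a)] If $|q|>0$ and $|b|,|c|\le|q|/40$, then every $q(I)$ as in Lemma~\ref{window} meets a bond between $p$ and $q$ of perimeter at most $2\tau$. The vertices of $q$ on this bond are close.
\item[(b)] A vertex of $q$ that lies between two close vertices is joined to $p$ by a path of length at most $\omega P$.
\end{itemize}
In particular, if $\Ga$ is a subdiagram as in {\rm(I2)} between a face $\Pi$ and a taut section $w$, then every vertex of $\Ga\wedge w$ is joined in $\Ga$ to $\p\Pi$ by a path of length at most $\omega|\p\Pi|$.
\end{lem}

\begin{proof}
(a) Lemma~\ref{window} gives a bond. If it is defined by a face $\pi$, then by Lemma~\ref{deg} its perimeter is less than $(2\cdot0.527+1)|\p\pi|<2^{18}|A_j|\le2\tau$.

(b) Suppose that two consecutive close vertices are at least $40\tau$ apart along $q$. The paths joining them to $p$ are disjoint, since $q$ is taut. Apply (a) to the subdiagram between these paths and to the middle fifth of its side on $q$. This gives a close vertex strictly between the two, a contradiction. So the vertex in question is joined to $p$ by a path of length at most $21\tau<\omega P$.
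\end{proof}

A {\em relator cycle} is a closed path $C$ in $X$ labeled $A_j^n$. If it starts at $g$, put $a=gA_jg^{-1}$, and let $F_C$ be the image of $g\F(A_j)g^{-1}$ in $G$. The element $a$ rotates $C$ by one period and normalizes $F_C$.

\begin{lem}\label{cycle}
Let $C$ be a relator cycle of length $P$, and let $p$ be an arc of $C$.
\begin{itemize}
\item[(a)] If $|p|\le0.4P$, then $p$ is a quasigeodesic. If $|p|\le P/2$, then $d(p_-,p_+)\ge0.9|p|$.
\item[(b)] Every element of $F_C$ moves every vertex of $C$ by at most $4\omega P$.
\item[(c)] If $0.001P\le|p|\le0.3P$ and $z\in G$ moves both ends of $p$ by at most $|p|/40$, then $z\in\langle a\rangle F_C$.
\end{itemize}
\end{lem}

\begin{proof}
Write $A=A_j$. By (I1), all faces of a reduced diagram of perimeter less than $\rho P$ have rank less than $j$. So its $A^{\pm1}$-periodic sections are smooth.

(a) Let $t$ be a geodesic with the same ends as $p$. If $|p|+|t|<\rho P$, in particular if $|p|\le0.4P$, then $|t|\ge\rho|p|$ by (I3). Otherwise $|t|\ge\rho P-|p|\ge0.9|p|$.

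(b) We work in $B(j-1)$. Let $T\in\F(A)$, and let $A^{e}$, $e>0$, centralize $\F(A)$. For a large multiple $N$ of $e$, take a reduced diagram with boundary $bpcq^{-1}$, where $\ph(b)=\ph(c)^{-1}=T$ and $\ph(p)=\ph(q)=A^N$. Lemma~\ref{thin}(a) gives close vertices near the first and last fifths of $q$. Apply Lemma~\ref{thin}(b) to a vertex $q(ie|A|)$ in the middle third of $q$. We obtain an equality $TA^h=S$ in $B(j-1)$, where $h\in\mathbb Z$ and $|S|\le\omega P+|A|$.

For every $M>0$ we have $S^M\in\F(A)A^{hM}$. By (I3), $\rho|h|M|A|\le M|S|+O(1)$, and therefore $|h||A|\le|S|/\rho$. So $T$ has length at most $3\omega P$. Since $A$ normalizes $\F(A)$, elements of $F_C$ move each phase vertex of $C$ by at most $3\omega P$, and (b) follows.

(c) Join the ends of $p$ and $q=zp$ by geodesics and take a reduced diagram for the quadrilateral. Its perimeter is less than $\rho P$, so $p$ and $q$ are smooth. Apply Lemma~\ref{thin}(a) to the intervals $[0.1|q|,0.3|q|]$ and $[0.7|q|,0.9|q|]$. The two bonds have perimeter at most $2\tau<10^{-6}|q|$. Hence they are disjoint, and they define a contiguity subdiagram whose contiguity arcs are longer than $0.3|q|>10^{-4}P$. By (I4), $zgA^iT=gA^{i'}$ for some $i,i'$ and $T\in\F(A)$. So $z\in\langle a\rangle F_C$.
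\end{proof}

\medskip

We now define two procedures by simultaneous recursion on the length of the input. Here are their specifications. The letter $C_0$ denotes a constant that depends only on $n$.

\begin{itemize}
\item[(G)] For a word $W$, $\Geo(W)$ is a finite labeled graph with two marked vertices. Every path from the first of them to the second has label equal to $W$ in $G$. Every geodesic word equal to $W$ is the label of such a path.

\item[(S)] For a geodesic word $U$, $\Split(U)$ is a list of at most $C_0$ pairs of words $(V_1,V_2)$ with $V_1V_2=U$ in $G$ and the following property. Let $q$ be a quasigeodesic of length $L\ge10^{20}$ with $d(q_-,1),\,d(q_+,U)\le L/40$. Let $J$ be either of the intervals $[0.24L,0.46L]$, $[0.54L,0.76L]$. Then there are a vertex $x\in q(J)$ and a pair in the list such that
$$
|V_1|,|V_2|\le0.95L,\qquad d(x,V_1)\le10^{-5}L .
$$
\end{itemize}

A breadth-first search in $\Geo(W)$ yields the shortlex least geodesic word equal to $W$, which we denote by $\overline W$. For $|W|\le10^{30}$, we take $\Geo(W)$ from a finite table. Both procedures use a subroutine $\Hull$, which we describe first.

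A {\em segment} is a pair of words $(T,U)$ with $U$ geodesic. It represents the path in $X$ that starts at $T$ and has label $U$. Given a segment and a number $r_0$, we grow a tree with this segment as its root. Put $r_e=0.8^er_0$, and let $E\ge0$ be the least integer with $r_E\le10^{21}$. The children of a node $(T,U)$ of level $e<E$ are the segments
$$
(T,U),\qquad (T,\overline{V_1}),\qquad (TV_1,\overline{V_2}),
$$
where $(V_1,V_2)$ runs over the pairs in $\Split(U)$ with $|V_1|,|V_2|\le r_e$. We discard the children whose second word is longer than $2r_{e+1}$. A {\em leaf} is a node $(T,U)$ of level $E$ together with an arbitrary word $S$ of length at most $2r_E$. Its {\em position} is the vertex $TS$ of $X$.

We say that a node $(T,U)$ of level $e$ {\em tracks} a vertex $v$ if there is a quasigeodesic $q'q''$ of length at most $r_e$ such that
$$
q'_+=v,\qquad d(T,q'_-)\le|q'|/40,\qquad d(TU,q''_+)\le|q''|/40 .
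$$
In this case $|U|\le1.025r_e$ and $d(T,v)\le1.025r_e$.

\begin{lem}\label{track}
Assume {\rm(G)} and {\rm(S)} for words of length at most $2r_0$. If the root tracks $v$, then so do all nodes of some branch from the root to level $E$. Hence $v$ is the position of a leaf at the last node of this branch.
\end{lem}

\begin{proof}
Let a node $(T,U)$ of level $e<E$ track $v$ by means of $q=q'q''$, and let $L=|q|$. If $L\le r_{e+1}$, the child $(T,U)$ tracks $v$. Otherwise $L>10^{20}$ and (S) applies. If $|q'|\le L/2$, use the second interval $J$ and truncate $q$ at $x$. The new path has length at most $0.76L\le r_{e+1}$. Its part after $v$ has length at least $0.04L$, and $10^{-5}L\le0.04L/40$. So $(T,\overline{V_1})$ tracks $v$. If $|q'|>L/2$, use the first interval and the child $(TV_1,\overline{V_2})$.
\end{proof}

The input of $\Hull$ is a number $\ell$ and words $U_1,\dots,U_k$ of length at most $\ell$, where $k\le10^4$. Let $y_0,\dots,y_k$ be vertices of $X$ with $y_i=y_{i-1}U_i$. We put $y_{-1}=y_0$ and $y_{k+1}=y_k$. For $1\le i\le k$, take a root of {\em type} $i$ that represents a geodesic from $y_{i-2}$ to $y_{i+1}$. Add two roots, of types $1$ and $k$, that represent the trivial paths at $y_0$ and $y_k$. Grow trees from all these roots with $r_0=4\ell$. A leaf inherits the type of its root. For a leaf of type $i$, the construction provides a word from $y_i$ to its position of length at most
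\begin{equation}\label{conn}
2\ell+\sum_{e<E}r_e+2r_E\le22\ell .
\end{equation}

Next we {\em link} certain pairs of nodes $(T,U)$, $(T',U')$ of the same level $e$ by words $D$ such that $TD=T'$ in $G$ and $|D|\le3r_e$. Two roots, possibly equal, that start at $y_i$ and $y_{i'}$ with $|i-i'|\le3$ are linked by the corresponding subword of $(U_1\dots U_k)^{\pm1}$. Suppose that two nodes of level $e$ are linked by $D$, and consider a child of each. Their first words are $TV$ and $T'V'$, where $|V|,|V'|\le r_e$. We compute $\overline{V^{-1}DV'}$, and we link the children by this word if its length is at most $3r_{e+1}$.

The output of $\Hull$ is a graph $Y$ whose vertices are the leaves. Two leaves with words $S,S'$ are joined by an edge labeled $\alpha\in\A^{\pm1}$ if their nodes are linked by a word $D$ and $S^{-1}DS'=\alpha$ in $G$. This condition is checked in the table. Taking positions defines a label-preserving map $Y\to X$. Let $\hat y_0,\hat y_k$ be the leaves with empty words $S$ at the ends of the constant branches of the two additional trees. Note that $\Hull$ calls $\Geo$ and $\Split$ only on words of length at most $5r_0=20\ell$.

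\begin{lem}\label{hull}
Assume {\rm(G)} and {\rm(S)} for words of length at most $20\ell$. Let $q=q_1\dots q_k$ be a path in $X$, where $q_i$ goes from $x_{i-1}$ to $x_i$. Suppose that any three or fewer consecutive $q_i$ form a quasigeodesic, and that
$$
0<|q_i|\le1.1\ell,\qquad \max_i d(x_i,y_i)\le\min_i|q_i|/40 .
$$
\begin{itemize}
\item[(a)] The path $q_2\dots q_{k-1}$ lifts to $Y$ so that the vertices of $q_i$ other than $x_{i-1}$ lift to leaves of type $i$.
\item[(b)] If $x_0=y_0$ and $x_k=y_k$, then $q$ lifts to a path from $\hat y_0$ to $\hat y_k$.
\end{itemize}
\end{lem}

\begin{proof}
For $2\le i\le k-1$, the root from $y_{i-2}$ to $y_{i+1}$ tracks every vertex of $q_i$ by means of $q_{i-1}q_iq_{i+1}$. In case (b) the same is true for $i=1,k$, with the missing factor omitted. For each vertex, choose a branch and a leaf by Lemma~\ref{track}. In case (b), use the constant branches for $x_0$ and $x_k$.

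The roots chosen for two consecutive vertices are linked. At level $e\ge1$, the initial vertices of the two chosen nodes are at distance at most $2.05r_e+1\le3r_e$. By induction, these nodes are linked at every level. So the chosen leaves are joined by the required edge.
\end{proof}

We can now define $\Split(U)$. If $|U|<10^{19}$, the list is empty. Otherwise let $u$ be the path labeled $U$ that starts at $1$, and put $h=\lfloor10^{-15}|U|\rfloor$ and $k=10^4$. A {\em grid vertex} is a vertex $u(ih)$, $i\in\mathbb Z$. First we put in the list the factorizations of $U$ at all grid vertices.

Then, for every sequence $y_0,\dots,y_k$ of grid vertices that follow each other on $u$ with a constant step $\ell>0$, we apply $\Hull$ to the subwords between them and obtain a graph $Y$. For all integers $0<K'<K\le n$, we look for a shortest word $Z$ with the following property:
\begin{itemize}
\item[$(*)$] $Y$ contains a path labeled $Z^K$ whose vertices after $0$, $K'$ and $K$ copies of $Z$ have types $2$, $k/2$ and $k-1$, respectively.
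\end{itemize}
To find it, we try all sequences $\nu_0,\dots,\nu_K$ of vertices with $\nu_0,\nu_{K'},\nu_K$ of these types. For each sequence we search for a shortest path from $(\nu_0,\dots,\nu_{K-1})$ to $(\nu_1,\dots,\nu_K)$ in the $K$th direct power of the labeled graph $Y$. Since $K\le n$, this takes time polynomial in the size of $Y$.

If $Z$ exists, we fix one such word and one such path. Let $T,T'$ be the words \eqref{conn} from $y_2$ and $y_{k-1}$ to the positions of its endpoints. Let $U'$ be the part of $U$ before $y_2$, and $U''$ the part after $y_{k-1}$. For $0\le i\le n-K$, we add to the list the pair
\begin{equation}\label{pair}
V_1=U'\,T\,Z^{-i}\,T^{-1},\qquad V_2=T\,Z^{K+i-n}\,(T')^{-1}\,U'' .
\end{equation}
Since $Z^n=1$ and $y_2TZ^K=y_{k-1}T'$, we have $V_1V_2=U$ in $G$. The number of pairs is bounded in terms of $n$.

\begin{lem}\label{split}
If {\rm(G)} and {\rm(S)} hold for words shorter than $U$, then {\rm(S)} holds for $U$.
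\end{lem}

\begin{proof}
Let $q$ and $L$ be as in (S), so that $0.9L\le|U|\le1.05L$. Join the ends of $q$ and $u$ by geodesics and take a reduced diagram. Apply Lemma~\ref{window} to $[0.25L,0.45L]$ or $[0.55L,0.75L]$, according to the choice of $J$. We obtain a vertex $x=q(\xi)$, $\xi\in J$, that lies on $u$ or on an arc $\Ga_q\wedge q$. In the latter case let $P=|\p\Pi|$. By Lemma~\ref{thin}, $x$ is joined in $\Ga_q$ to a vertex $x^*$ of $\p\Pi$ by a path of length at most $\omega P$.

If $x$ lies on $u$, or if $P\le10^{-5}L$, then $x$ is within $10^{-5}L$ of a grid vertex. The factorization at this vertex has both factors shorter than $0.8L$, and we are done.

Assume that $P>10^{-5}L$. Let $C$ be the relator cycle in $X$ corresponding to $\p\Pi$, with period $A$. Put $u^\circ=\Ga_u\wedge u$ and $p=\Ga_u\wedge\p\Pi$. Orient $C$ so that $p$ runs in the direction of $u^\circ$, and let $a$ be the rotation by one period in this direction. By Lemma~\ref{deg}, and since $u$ is geodesic,
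$$
0.0094P\le|u^\circ|\le0.5001P .
$$
Choose the grid vertices $y_0,\dots,y_k$ on $u^\circ$ so that $y_0$ is within $h$ of $u^\circ_-$ and the step $\ell$ is as large as possible. Then
\begin{equation}\label{ell}
9\cdot10^{-7}P\le\ell\le5.1\cdot10^{-5}P,\qquad \ell\le1.05\cdot10^{-4}L ,
\end{equation}
and $y_k$ is within $(k+1)h\le2\ell$ of $u^\circ_+$.

By Lemma~\ref{thin}, each $y_i$ is joined in $\Ga_u$ to a vertex $x_i$ of $p$ by a path of length at most $\omega P\le\ell/90$. These paths are disjoint, so the $x_i$ occur on $p$ in order. As $p$ is taut in $\Ga_u$, the arc $p_i$ from $x_{i-1}$ to $x_i$ satisfies $0.97\ell\le|p_i|\le1.08\ell$. By Lemma~\ref{cycle}(a), Lemma~\ref{hull}(a) applies to $p_1\dots p_k$.

Put $w=x_2$. Since $|A|\le2^{-48}P$ is much smaller than $\ell$, we can choose $K'<K<n$ such that $a^{K'}w$ and $a^Kw$ are interior vertices of $p_{k/2}$ and $p_{k-1}$. The lift of the arc from $w$ to $a^Kw$ shows that $(*)$ holds for a cyclic permutation of $A^{\pm1}$. So the procedure finds a word $Z$ with $|Z|\le|A|$.

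Let $o=y_2T$ and $z=oZo^{-1}$. By \eqref{conn},
\begin{equation}\label{near}
d(o,w)\le24\ell,\qquad d(z^{K'}o,a^{K'}w)\le24\ell .
\end{equation}
The element $z$ moves $o$ and $z^{K'}o$ by at most $|A|$, so it moves $w$ and $a^{K'}w$ by at most $49\ell$. The arc of $p$ between these two vertices has length $K'|A|$, and
$$
0.001P<4800\ell\le K'|A|\le5400\ell<0.28P .
$$
By Lemma~\ref{cycle}(c), $z\in a^jF_C$ for some integer $j$ with $|j|\le n/2$. Since $a$ normalizes $F_C$, Lemma~\ref{cycle}(b) gives
\begin{equation}\label{orbit}
d(z^iw,a^{ij}w)\le4\omega P\qquad\text{for all } i\in\mathbb Z .
\end{equation}

We claim that $j=1$. By \eqref{near}, $d(w,z^iw)\le i|A|+48\ell$ for $i\ge0$. If $|j|\ge2$, choose $i$ with $n/4\le i|j|\le n/2$. Then \eqref{orbit} and Lemma~\ref{cycle}(a) give
$$
0.9\,i|j||A|\le0.5\,i|j||A|+49\ell .
$$
So $0.1P\le49\ell$, contrary to \eqref{ell}. Next, \eqref{near} and \eqref{orbit} give $d(a^{jK'}w,a^{K'}w)\le49\ell$. If $j=0$ or $j=-1$, both arcs of $C$ between these vertices have length at least $K'|A|\ge4800\ell$, contrary to Lemma~\ref{cycle}(a). The claim is proved.

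Travel along $C$ from $w$ against its orientation. We leave $p$ at $p_-$, pass an arc shorter than $L/20$, and follow $\Ga_q\wedge\p\Pi$ through $x^*$. We then pass another arc shorter than $L/20$, return to $p$ at $p_+$, and reach $a^Kw$ after exactly $n-K$ periods. Let $i$ be the number of full periods traversed before $x^*$, and take the pair \eqref{pair} with this $i$. Then $V_1=z^{-i}y_2$ in $G$, and by \eqref{orbit}
$$
d(x,V_1)\le d(x,x^*)+|A|+4\omega P+d(w,y_2)\le7\omega P<10^{-5}L .
$$

It remains to estimate the lengths. Let $q(\sigma)$ be the initial vertex of $\Ga_q\wedge q$. Since $u$ is geodesic,
$$
|U'|\le L/40+\sigma+L/20+4\ell .
$$
Since the contiguity arcs of $\Pi$ are taut in $\Ga_u$ and $\Ga_q$,
$$
i|Z|\le i|A|\le4\ell+L/20+(\xi-\sigma)/\rho .
$$
Together with $2|T|\le44\ell$ and $\xi\le0.76L$, this gives
$$
|V_1|\le0.125L+0.76L/\rho+52\ell<0.95L .
$$
The vertices $y_{k-1}$ and $a^Kw$ are within $5\ell$ of the ends of $u^\circ$ and $p$, measured along these paths. So the same computation at the other end, with $L-\xi\le0.76L$, gives $|V_2|\le0.925L+60\ell<0.95L$.
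\end{proof}

Finally, we define $\Geo(W)$ for $L=|W|>10^{30}$. Write $W=W_0W_1$ with $|W_1|=\lfloor10^{-5}L\rfloor$, and compute $U=\overline{W_0}$. If $|U|\le L/2$, we return $\Geo(UW_1)$.

Otherwise we form all sequences of words that can be obtained from the one-term sequence $(U)$ in at most $420$ steps. A step replaces a term by two terms $\overline{V_1},\overline{V_2}$, where $(V_1,V_2)$ is a pair returned by $\Split$ for this term and $|V_1|,|V_2|\le0.95L$. We keep the sequences all of whose terms have length at most $L/95$. In each of them we append $W_1$ to the last term and apply $\Hull$ with $\ell=L/90$ and $y_0=1$. We return the union of the resulting graphs, in which all vertices $\hat y_0$ are identified, and so are all vertices $\hat y_k$.

\begin{lem}\label{geo}
If {\rm(G)} and {\rm(S)} hold for words shorter than $W$, then {\rm(G)} holds for $W$.
\end{lem}

\begin{proof}
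We may assume that $|U|>L/2$. The graph maps to $X$, and its marked vertices map to $1$ and $W$. This proves the first part of (G).

Let $q$ be a geodesic from $1$ to $W$, so that $0.49L\le|q|\le L$. We subdivide $q$ while performing the steps. We maintain the condition that every piece of $q$ has length at least $0.0024L$, and that its ends are within $10^{-5}L$ of the ends of the corresponding term. This holds at the start. If a piece is longer than $L/100$, then (S) applies to it, and splitting it at the vertex $x$ preserves the condition.

After fewer than $420$ steps, all pieces have length at most $L/100$ and all terms have length at most $L/95$. Once $W_1$ is appended, we have $y_k=q_+$. Since $10^{-5}L\le0.0024L/40$, Lemma~\ref{hull}(b) shows that $q$ lifts to a path between the marked vertices.
\end{proof}

{\em Proof of Theorem~\ref{main}:} By Lemmas~\ref{split} and~\ref{geo} and induction on the length, (G) and (S) hold for all inputs. Let $\Theta(L)$ be the largest running time of $\Geo$ and $\Split$ on words of length at most $L$. We include in it the computation of $\overline W$.

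A node in $\Hull$ has at most $2C_0+1$ children. So level $e$ has at most $(k+2)(2C_0+1)^e$ nodes. The number of calls made at this level is at most a constant times the square of this number, and the calls are on words of length at most $5r_e=20\ell\cdot0.8^e$. There are $O(\log\ell)$ levels, so the size of $Y$ and the work done outside the calls are polynomial in $\ell$.

On an input of length $L$, each of $\Geo$ and $\Split$ runs $\Hull$ a bounded number of times, always with $20\ell<L/4$. In addition, $\Geo$ makes a bounded number of calls on words of length at most $(1-10^{-6})L$. Hence, for a constant $C_1$ and all large $L$,
\begin{equation}\label{rec}
\Theta(L)\le C_1\Theta\bigl((1-10^{-6})L\bigr)+\sum_{e}C_1^{e+1}\,\Theta(0.8^eL/4)+C_1L^{C_1},
\end{equation}
where the sum is over the $e\ge0$ with $0.8^eL/4\ge1$. Choose $\kappa\ge C_1$ so large that
$$
C_1(1-10^{-6})^\kappa+\sum_{e\ge0}C_1^{e+1}(0.8^e/4)^\kappa\le\tfrac12 .
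$$
Induction on $L$ in \eqref{rec} gives $\Theta(L)=O(L^\kappa)$. Thus $\overline W$ is computable in polynomial time.

Retain the vertices and edges of $\Geo(W)$ that lie on shortest paths between the marked vertices. By (G), their image in $X$ is the union of all geodesics from $1$ to $W$. To construct this image, it suffices to solve polynomially many instances of the word problem, each of length at most $2|W|$. \qed

\section{Proofs of Corollaries~\ref{conj} and~\ref{ident}}

{\em Proof of Corollary~\ref{conj}:} A word $W$ is trivial in $G$ if and only if $\overline W$ is empty.

Let $U,V$ be two words. As long as a cyclic permutation of one of them is not geodesic, we replace that word by a geodesic for this permutation. Each replacement decreases the length, so we may assume that all cyclic permutations of $U$ and $V$ are geodesic. We may also assume that both words are nonempty.

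Suppose that they are conjugate, and take $U',V',S$ as in (I5). Then $|V|\le|U|+2|S|$ and $|U|\le|V|+2|S|$, whence $|V|\le2|U|$ and $|S|\le0.0102|V|$. If $|V|<100$, then $|S|\le1$. Otherwise let $V''$ be the prefix of $V'$ of length $\lfloor|V|/2\rfloor$. The geodesic labeled $V'$ that starts at $S$ ends at $U'S$. Since $0.0102\le0.49/40$, the root $(1,U')$ with $r_0=2|U|$ tracks the vertex $SV''$. By Lemma~\ref{track}, this vertex is the position of a leaf.

The tree is constructed in polynomial time, by the estimates in the proof of Theorem~\ref{main}. So for each pair $U',V'$ we obtain polynomially many candidates for $S$, and we test each of them by the algorithm for the word problem. \qed

\medskip

{\em Proof of Corollary~\ref{ident}:} A word $W$ in $m\ge2$ variables is a law in all groups of exponent $n$ if and only if $W=1$ in $B(m,n)$. We may assume that $m\le|W|+2$, so it suffices to show that the running time is polynomial in $|W|$ and $m$.

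A geodesic word equal to $W$ contains only letters that occur in $W^{\pm1}$, because erasing the other letters defines an endomorphism that fixes $W$. Hence, up to renaming the letters, one finite table serves for all $m$. The bounds on the number of nodes and of recursive calls do not depend on $m$. The number of leaves at a node is polynomial in $m$. So only the last term of \eqref{rec} changes, by a factor polynomial in $m$, and the same is true of the bound on $\Theta(L)$. \qed

\section{Proof of Theorem~\ref{dehn}}

We will show that the faces whose perimeters lie in a range of ratio $2^{-20}n$ can be removed from a diagram at the cost of multiplying the total perimeter by $8$.

Fix $s>0$ and put $\sigma=2^{20}s/n$. Let $\D$ be a reduced diagram all of whose faces have perimeter at most $s$. Call a face {\em large} if its perimeter exceeds $\sigma$. Put $\chi(\D)=1$ if $\D$ has a large face, and $\chi(\D)=0$ otherwise. Consider the ways to cut $\D$ into disk subdiagrams, each of which is a single face or has no large faces. Let $\mu(\D)$ be the least possible sum of their perimeters.

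\begin{lem}\label{scale}
Let $\p\D=pt$. Suppose that either $p$ is trivial and $\alpha=0$, or $p$ is smooth of rank $j$ and $\alpha=|A_j|\le s/n$. Then
\begin{equation}\label{mu}
\mu(\D)\le8|t|-4|p|-\chi(\D)(\sigma-2^{20}\alpha).
\end{equation}
\end{lem}

\begin{proof}
Note that $\sigma-2^{20}\alpha\ge0$. If $\chi(\D)=0$, then $\mu(\D)\le|t|+|p|\le8|t|-4|p|$, since $\rho|p|\le|t|$. Assume that $\chi(\D)=1$, and use induction on the number of faces.

Apply (I2) to the sections $p$ and $t$. We get a face $\Pi$ of perimeter $P$ with contiguity subdiagrams $\Ga_p$ and $\Ga$ to $p$ and $t$, of degrees $\delta_p$ and $\delta$. Here $\Ga_p$ may be absent. By Lemma~\ref{deg}, $\delta_p<0.526$, so $\delta>0.464$. Put $t_1=\Ga\wedge t$.

Cutting $\Pi$ and $\Ga$ off $\D$ leaves a diagram $\D'$ with boundary $pt'$, where
$$
|t'|\le|t|-|t_1|+(1-\delta+2\gamma)P .
$$
The boundary of $\Ga$ consists of a smooth section of length $\delta P$, whose period has length $P/n\le s/n$, and of a path of length at most $|t_1|+2\gamma P$. Apply the induction hypothesis to $\Ga$ and $\D'$. Since $2^{20}P/n\le P$, we obtain
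\begin{equation}\label{step}
\begin{split}
\mu(\D)\le{}&8|t|-4|p|+(9-12\delta+32\gamma)P\\
&-\chi(\Ga)(\sigma-P)-\chi(\D')(\sigma-2^{20}\alpha).
\end{split}
\end{equation}

Suppose that $\delta_p<0.01$. Then $\delta>0.98$, and the coefficient $9-12\delta+32\gamma$ is less than $-2$. Either $P>\sigma$, or $\chi(\Ga)=1$, or $\chi(\D')=1$. In each case \eqref{step} implies \eqref{mu}.

Suppose that $\delta_p\ge0.01$. By Lemma~\ref{deg}, $P<1.1\cdot10^5\alpha$. If $\chi(\Ga)=1$, then \eqref{step} gives
$$
\mu(\D)\le8|t|-4|p|-\sigma+4.5P ,
$$
and \eqref{mu} follows because $4.5P<2^{20}\alpha$.

It remains to treat the case $\delta_p\ge0.01$, $\chi(\Ga)=0$. Put $p_1=\Ga_p\wedge p$. By Lemma~\ref{deg},
$$
|p_1|<0.527P,\qquad |t_1|>0.44P,\qquad |\p\Ga_p|<1.06P .
$$
By (I1), the faces of $\Ga_p$ have perimeter less than $1.12P<\sigma$. So the subdiagram $M=\Ga\cup\Pi\cup\Ga_p$ has no large faces. It is bounded by $t_1$, $p_1$ and two bridges of total length less than $0.0101P$.

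Cutting $M$ out along the bridges leaves two diagrams, at least one of which has a large face. Their sections on $p$ have total length $|p|-|p_1|$. The remaining parts of their boundaries have total length at most $|t|-|t_1|+0.0101P$. Applying the induction hypothesis to both and adding $|\p M|$, we get
$$
\mu(\D)\le8|t|-4|p|-(\sigma-2^{20}\alpha)-7|t_1|+5|p_1|+0.091P .
$$
Since $7\cdot0.44>5\cdot0.527+0.091$, this proves \eqref{mu}.
\end{proof}

{\em Proof of Theorem~\ref{dehn}:} Let $\D$ be a reduced diagram of perimeter $x$. If it has no faces, it has $x/2$ edges, so assume that it has a face. Put $N=2^{-20}n$ and $\e=\e_n$, so that $N^\e=8$. Put $s_r=\rho^{-1}xN^{-r}$. By (I1), all faces have perimeter between $n$ and $s_0$. In particular, $x\ge\rho n\ge N$.

Apply Lemma~\ref{scale} to $\D$, with $p$ trivial and $s=s_0$, and set the large faces aside. Then apply it to each remaining piece with $s=s_1$, and so on. The pieces obtained in round $r=0,1,\dots$ have total perimeter at most $8^{r+1}x$. Every face with perimeter in $(s_{r+1},s_r]$ is one of these pieces.

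Let $R$ be the largest integer with $s_R\ge n$. Then $N^R\le x/(\rho n)\le x/N$, and so $8^R\le x^\e/8$. Therefore
$$
\sum_\Pi|\p\Pi|\le\sum_{r=0}^R8^{r+1}x\le\tfrac{64}{7}\,8^Rx\le\tfrac87x^{1+\e}.
$$
Since $x^\e\ge8$, the number of edges of $\D$ is
$$
\tfrac12\Bigl(x+\sum_\Pi|\p\Pi|\Bigr)\le\bigl(\tfrac1{16}+\tfrac47\bigr)x^{1+\e}<x^{1+\e}.
$$
The number of vertices is at most twice the number of edges. The number of faces is at most $\frac2nx^{1+\e}$, because each face has perimeter at least $n$. By (I1), the same argument applies to the presentation of $B(i)$ for every $i$. \qed

\end{document}
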